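\documentclass[a4paper,11pt]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bL}{\mathbb{L}}
\renewcommand{\L}{\mathrm{L}}
\newcommand{\B}{\mathrm{B}}
\newcommand{\PL}{\mathrm{PL}}
\newcommand{\G}{\mathrm{G}}
\newcommand{\UV}{\mathrm{UV}^1}
\newcommand{\Th}{\mathrm{Th}}
\newcommand{\cyl}{\mathrm{cyl}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ob}{\mathrm{ro}}
\newcommand{\pob}{\overline{\mathrm{ro}}}
\newcommand{\ptso}{\overline{\mathrm{tso}}}
\newcommand{\pS}{\overline{\mathcal{S}}}
\renewcommand{\theenumi}{\roman{enumi}}
\swapnumbers

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem*{Main}{Main Theorem}
\newtheorem*{IntroCor}{Corollary}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Preliminaries}[Thm]{Preliminaries}

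\title{Homology manifolds without euclidean bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an oriented finite Poincar\'e complex of dimension at least $6$ is homotopy equivalent to a closed ANR homology manifold if and only if its periodic total surgery obstruction vanishes. No assumption is made on its Spivak normal fibration. This statement was asserted by Bryant, Ferry, Mio and Weinberger, and Hebestreit, Land, Weiss and Winges showed that it is incompatible with the theorem of Ferry and Pedersen on euclidean reductions for homology manifolds. It is therefore the latter that fails. We give an oriented counterexample to it in dimension $7$, the lowest possible.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By a closed homology $d$-manifold we mean a compact finite-dimensional ANR with the local homology of $\R^d$. Ranicki's total surgery obstruction decides which Poincar\'e complexes of dimension at least $5$ are realised by topological manifolds \cite{R92}. Bryant, Ferry, Mio and Weinberger asserted in \cite{BFMW} that, from dimension $6$ on, its periodic variant $\ptso(X)$ does the same for homology manifolds. Their construction starts from a degree one normal map with a manifold as source, and so requires a reduction of the Spivak normal fibration to a stable euclidean bundle. According to Ferry and Pedersen \cite[Theorem 16.6]{FP}, every homology manifold has such a reduction.

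Hebestreit, Land, Weiss and Winges discovered that these two statements cannot both hold \cite{HLWW}. From any non-trivial odd torsion element in the image of $J$ they built simply connected Poincar\'e complexes $E$ with $\ptso(E)=0$ and without a euclidean reduction. In view of the erratum \cite{Err}, the theorem of \cite{BFMW} has since been available only for complexes with a reduction. The theorem of Ferry and Pedersen is expected to be the false one, see \cite{HLWW,LV}. To our knowledge, however, no counterexample to it has been given, and it has remained open whether the complexes $E$ are realised by homology manifolds.

The goal of this paper is to settle the matter.

\begin{Main}
A connected oriented finite Poincar\'e complex $X$ of dimension $d\geq 6$ is homotopy equivalent to a closed homology $d$-manifold if and only if $\ptso(X)=0$.
\end{Main}

\begin{IntroCor}
All the complexes $E$ of \cite[Main Theorem]{HLWW} are homotopy equivalent to closed homology manifolds. A closed oriented homology $d$-manifold whose Spivak normal fibration has no euclidean reduction exists if and only if $d\geq 7$.
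\end{IntroCor}

As in \cite{BFMW}, the homology manifold arises as a limit of polyhedra, each of which satisfies Poincar\'e duality with very fine control over its predecessor. What is new is the way these polyhedra are found. Controlled surgery needs a manifold only as the \emph{source} of a normal map. We therefore cut $X$ into a small number of Poincar\'e pieces, each of which has a reduction, and replace the pieces by manifolds one at a time. Each manifold is glued to the union of the earlier ones by a controlled equivalence, and no compatibility between the reductions is required. The $\pi$-$\pi$-theorem removes all obstructions until the last piece is reached, and the obstruction met there is $\ptso(X)$.

Such decompositions go back to the patch spaces of Jones \cite{Jones}. Their relevance here was pointed out in \cite[Section 3]{HLWW}, where it is shown that the complexes $E$ have two patches, and where Weinberger is credited with the suggestion that this case should be more tractable.

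In the final section we construct the $7$-dimensional example, and record what the Main Theorem says for simply connected and for aspherical complexes.

\section{Proof of the main result}

We first list the conventions and the results from the literature that we use. All Poincar\'e complexes are oriented, all normal maps have degree one, and L-groups carry the decoration $h$. We write $\bL$ for the periodic quadratic L-spectrum of $\Z$.

\begin{Preliminaries}
\begin{enumerate}
\item Let $Z$ be a compact connected polyhedron with a metric. A space over $Z$ is a compact polyhedron with a \emph{control map} to $Z$. A $\delta$-homotopy is one whose tracks have diameter less than $\delta$ in $Z$, and $\delta$-equivalences are defined accordingly. A map $A\to A'$ is \emph{$\delta$-$2$-connected} if the following holds: given a map to $A'$ from a polyhedron $K$ of dimension at most $2$ and a lift to $A$ on a subpolyhedron $K_0$, the lift extends over $K$ after a $\delta$-homotopy of the map relative to $K_0$. We call $A$ $\UV(\delta)$ if its control map is $\delta$-$2$-connected. A pair is \emph{$\delta$-Poincar\'e} if, for a triangulation of mesh less than $\delta$ in $Z$, cap product with the fundamental cycle is a $\delta$-chain equivalence of geometric $\Z$-modules, and likewise on the boundary; see \cite[Section 2]{BFMW}.

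\item\label{conv} We suppress estimates by writing \emph{controlled} and $\UV$. A statement in these terms means that for each $\epsilon>0$ there is a $\delta>0$, depending only on $\epsilon$, $Z$ and the dimension, such that $\delta$-hypotheses give the $\epsilon$-conclusion. We shall only concatenate a number of such statements that is bounded in terms of the dimension.

The following elementary facts are used without comment. Being controlled Poincar\'e and being $\UV$ are invariant under controlled equivalences. Compact PL manifolds are $\delta$-Poincar\'e for every $\delta$ and every control map. Gluing controlled Poincar\'e pairs along a common controlled Poincar\'e part of their boundaries gives a controlled Poincar\'e pair. Controlled $2$-connected maps compose, and $A\cup A'$ is $\UV$ if $A$, $A'$ and $A\cap A'$ are.

We also admit the \emph{uncontrolled case}, in which $Z=\B\pi$ and all sizes are declared to be zero. Then $\UV$ means connected with fundamental group $\pi$, and duality is taken with coefficients in $\Z\pi$. We put $\L_n(Z)=\L_n(\Z\pi)$ in this case, and $\L_n(Z)=H_n(Z;\bL)$ otherwise.

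\item\label{surg} We need the following results of controlled surgery theory, for $n\geq5$.
\begin{enumerate}
\item[(a)] Controlled $n$-dimensional quadratic Poincar\'e complexes of geometric $\Z$-modules are classified, up to controlled bordism, by $H_n(Z;\bL)$. Here a homology class corresponds to the complex obtained by gluing up a representing cycle of quadratic Poincar\'e ads on a fine triangulation. In particular, forgetting control is the assembly map.
\item[(b)] Let $f\colon M\to Q$ be a normal map from a compact $n$-manifold to a controlled Poincar\'e pair which is $\UV$, and let $f$ be a controlled equivalence on the boundary. Then $f$ has an obstruction $\sigma_Z(f)\in\L_n(Z)$. It is natural in $Z$, additive under gluing, and zero if $f$ bounds a normal map to a controlled Poincar\'e pair. If it is zero, $f$ is normally bordant relative to the boundary to a controlled equivalence.
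\item[(c)] If $N$ is a compact $n$-manifold which is $\UV$, every element of $\L_{n+1}(Z)$ is the obstruction of a normal bordism, relative to the boundary, from $\id_N$ to a controlled equivalence.
\end{enumerate}
See Pedersen, Quinn and Ranicki \cite[Sections 3--5]{PQR}. Their Theorem 1 is displayed for a manifold $Q$, but the argument uses only the controlled duality of $Q$; for this form compare \cite{Ferry,HR}. In the uncontrolled case (b) and (c) are Wall's theorems \cite{Wall}. The identification of $\L_n(Z)$ will matter only for $n\geq\dim Z-1$, where it is immaterial whether $\bL$ or its connective cover is used.

All our bundles are PL. The manifolds produced by (b) and (c) then have PL normal bundles and dimension at least $5$, so by \cite{KS} we may and do take them to be PL.

\item\label{BW} Let $Z'$ be a connected space over $Z$, with a metric of its own. Let $M$ be a compact PL manifold of dimension at least $5$, and let $c\colon M\to Z'$ be controlled $2$-connected over $Z$. Then for any $\eta>0$ the map $c$ can be changed by a homotopy relative to $\partial M$, controlled over $Z$, so that $M$ becomes $\UV(\eta)$ over $Z'$. The estimate over $Z$ does not depend on $Z'$ or $\eta$. This is the controlled relative form of the Bestvina--Walsh theorem \cite{BFM}; see also \cite[Section 4]{BFMW}.

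\item\label{tso} Let $X$ be a triangulated Poincar\'e complex of dimension $d$ with fundamental group $\pi$. In the exact sequence
\[ H_d(X;\bL)\to \L_d(\Z\pi)\to \pS_d(X)\to H_{d-1}(X;\bL)\to \L_{d-1}(\Z\pi) \]
the class $\ptso(X)\in\pS_d(X)$ maps to the periodic reduction obstruction $\pob(X)$. The latter is the image of the obstruction $\ob(X)\in H_{d-1}(X;\tau_{\geq1}\bL)$ to a euclidean reduction. It is $2$-primary torsion, being the boundary of a class in normal L-homology. Since $\tau_{\geq1}\bL\to\bL$ is $2$-locally split, $\pob(X)=0$ if and only if $\ob(X)$ has odd order; see \cite[Sections 2 and 3]{HLWW}.

We use Ranicki's chain level description of these classes \cite{R92,KMM}. Let $Q$ be a finite $n$-dimensional normal space with a simplicial map to a subdivision of $X$. The preimages of the dual cells are normal ads, and their quadratic boundaries form a locally Poincar\'e quadratic complex $\Psi(Q)$ of dimension $n-1$ over $X$. Its underlying complex is the desuspended cone of the duality map of $Q$. The construction extends to pairs and ads and commutes with gluing. The assembly of $\Psi(X)$ is contractible, and $\Psi(X)$ represents $\ptso(X)$ up to sign. The assembly of any locally Poincar\'e null-bordism of $\Psi(X)$ is thus an element of $\L_d(\Z\pi)$ mapping to $\pm\ptso(X)$.

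If $F$ is a normal map of Poincar\'e complexes or pairs, the assembly of $\Psi(\cyl F)$ is the quadratic kernel of $F$ up to sign \cite[Sections 7.3 and 7.4]{R81}. For a highly connected map from an even-dimensional manifold, this kernel is Wall's form of intersection and self-intersection numbers \cite{R80}.

We take the subdivisions to be fine, and regard these complexes as controlled complexes over $X$. (By algebraic surgery, null-bordisms can be taken in a range of degrees independent of the subdivision.) If $Q$ is controlled Poincar\'e, then $\Psi(Q)$ is contractible with control.
\end{enumerate}
\end{Preliminaries}

\subsubsection*{Identifying the obstruction}

\begin{Lemma}\label{ident}
Let $X$ be as in the Main Theorem, and let $F\colon Q\to X$ be a map of finite $d$-dimensional normal spaces, where $X$ carries its Spivak structure. Use $F$ as control map.
\begin{enumerate}
\item If $Q$ is a Poincar\'e complex and is controlled Poincar\'e over $X$, then the surgery obstruction $\sigma(F)\in\L_d(\Z\pi)$ maps to $\pm\ptso(X)$.
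\item Suppose that $Q=Y\cup_B\cyl(\varphi)\cup M$, where $(Y,B)$ is a Poincar\'e pair with $\pi_1B=\pi_1Y=\pi$, $M$ is a manifold and $\varphi\colon\partial M\to B$ is a normal map. Then $\sigma(\varphi)=0$ in $\L_{d-1}(\Z\pi)$. If moreover $(Y,B)$ is controlled Poincar\'e and $B$ is $\UV$ over $X$, then $\sigma_X(\varphi)=\pm\pob(X)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The mapping cylinder of $F$ is a normal bordism, so $W=\Psi(\cyl F)$ is a locally Poincar\'e bordism between $\Psi(Q)$ and $\Psi(X)$.

In case (i), $\Psi(Q)$ is contractible with control. By (\ref{surg})(a) its homology class vanishes, so it has a locally Poincar\'e null-bordism $D$. The boundary of $D$ is contractible with control, so $D$ is a controlled Poincar\'e complex, and its assembly comes from $H_d(X;\bL)$. Hence $W\cup D$ is a null-bordism of $\Psi(X)$ whose assembly is $\pm\sigma(F)$ modulo the image of $H_d(X;\bL)$. This proves (i).

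In case (ii), $\Psi(Q)$ is the union of $\Psi(Y)$, $\Psi(\cyl\varphi)$ and $\Psi(M)$. The outer two terms and their boundaries have contractible assembly, as has $\Psi(X)$. This gives $\sigma(\varphi)=0$. Under the additional hypothesis the outer terms and their boundaries are contractible with control. So $\Psi(\cyl\varphi)$ is a controlled Poincar\'e complex with class $\pm\pob(X)$.

We must compare this class with $\sigma_X(\varphi)$, which is defined in \cite[Section 4]{PQR} by surgery and not on the chain level. A normal bordism of $\varphi$ can be absorbed into $M$, so we may assume that $\varphi$ is highly connected with control. Both classes are then given by quadratic structures on the kernel complex of $\varphi$.

If $d-1=2l$, the kernel is a geometric module in degree $l$, and the two structures are matrices $\psi,\psi'$ of small radius. When the positions of the basis elements are forgotten, they define the same quadratic form over $\Z$, by (\ref{tso}). So $\psi-\psi'$ is $(-1)^{l+1}$-symmetric with even diagonal. Therefore $\psi-\psi'=\chi-(-1)^l\chi^*$, where $\chi$ consists of the entries of $\psi-\psi'$ above the diagonal and half of those on it. As $\chi$ has small radius, the structures agree with control.

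If $d-1$ is odd, $\sigma_X(\varphi)$ is read off from a highly connected normal bordism $g$ from $\varphi$ to another highly connected map, see \cite[Section 6]{R01}. The quadratic Poincar\'e pair $\Psi(\cyl g)$ is determined by a quadratic form on the kernel of $g$. By the preceding argument this form agrees with Wall's form with control. Both structures on the kernel of $\varphi$ arise from it in the same way, namely by taking the algebraic boundary and projecting to the summand belonging to $\varphi$.
\end{proof}

\subsubsection*{Patch spaces}

A \emph{dissection} of $P$ is a cover by subpolyhedra $P_i$, $i\in I$, called \emph{patches}, with $|I|\geq2$. Its \emph{strata} are the $P_S=\bigcap_{i\in S}P_i$ for $\emptyset\neq S\subseteq I$, and we put $\partial P_S=\bigcup_{T\supsetneq S}P_T$. We pass freely between dissections and the diagrams $S\mapsto P_S$, using homotopy colimits.

A dissection of a space over $Z$ is \emph{Poincar\'e of dimension $d$} if each $(P_S,\partial P_S)$ is a controlled Poincar\'e pair of dimension $d+1-|S|\geq5$, the fundamental classes are related by the boundary maps, and each $P_S$ is $\UV$. Then $P$ itself is controlled Poincar\'e and $\UV$, and $P_j$ is a Poincar\'e ad with faces $P_{\{j,t\}}$. We call $P$ a \emph{patch space} if, in addition, its Spivak fibration has a PL reduction over each patch.

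The first lemma is the $\pi$-$\pi$-theorem for ads.

\begin{Lemma}\label{pipi}
Let $Q$ be a controlled Poincar\'e ad with faces $\partial_tQ$, $t\in T\neq\emptyset$, and a further, possibly empty, face $\partial_-Q$. Suppose that the strata $Q_U=\bigcap_{t\in U}\partial_tQ$ for $U\subseteq T$, including $Q_\emptyset=Q$, are $\UV$ and of dimension at least $5$. Let $f\colon M\to Q$ be a normal map of ads which is a controlled equivalence on all strata of $\partial_-Q$. Then $f$ is normally bordant, relative to $\partial_-M$, to a controlled equivalence on all strata.
\end{Lemma}

\begin{proof}
Fix $t\in T$ and go through the subsets $U\subseteq T\setminus\{t\}$ in order of decreasing cardinality. When we reach $U$, the map $f$ is a controlled equivalence over all faces of $Q_U$ other than $Q_{U\cup\{t\}}$. Since $f|\partial M_U$ bounds, the obstruction of $f|M_{U\cup\{t\}}$ vanishes, and we make this map a controlled equivalence. Now $f|M_U$ has an obstruction. We cancel it by attaching to $M_{U\cup\{t\}}$ a bordism from (\ref{surg})(c), and then make $f|M_U$ a controlled equivalence. Each bordism is extended over the larger strata by means of collars. This affects neither $\partial_-M$ nor the strata already treated.
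\end{proof}

In particular, in a Poincar\'e dissection any one patch with a PL reduction can be replaced by a PL manifold with faces, without changing the strata up to controlled equivalence. We call this \emph{straightening} the patch. Parts of a straightened patch can be handed over to another patch, as follows.

\begin{Lemma}\label{trade}
Let $P$ have a Poincar\'e dissection in which $P_j=M$ is a finely triangulated PL manifold with faces, and let $i\neq j$. We allow $i$ to be a new index, with $P_i=\emptyset$, if all strata have dimension at least $6$. Let $L\subseteq M$ be a subcomplex which contains $P_{\{i,j\}}$ and the $2$-skeleton $M^{(2)}$, such that $L\setminus P_{\{i,j\}}$ meets each stratum of $M$ in codimension at least $3$. Let $R$ be its second derived neighbourhood. Then
\[ P'_j=\overline{M\setminus R},\qquad P_i'=P_i\cup R\simeq P_i\cup L,\qquad P'_t=P_t\quad(t\neq i,j) \]
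is a Poincar\'e dissection, and $P'_{S\cup\{i\}}\to P_S$ is controlled $2$-connected whenever $j\in S$ and $i\notin S$. If $P$ is a patch space and $L=P_{\{i,j\}}\cup M^{(2)}$, then $P'$ is a patch space.
\end{Lemma}

\begin{proof}
Let $j\in S$ and $i\notin S$. Then $P'_S=\overline{P_S\setminus R}$, and $P'_{S\cup\{i\}}$ is the frontier of $R\cap P_S$ in $P_S$. These two spaces and $R\cap P_S$ are PL manifolds. The inclusion $R\cap P_S\to P_S$ is controlled $2$-connected, because $R$ contains the $2$-skeleton. The spaces $P'_S$ and $P'_{S\cup\{i\}}$ are deformation retracts, with control, of $P_S\setminus L$ and $(R\cap P_S)\setminus L$. By general position they too map to $P_S$ by controlled $2$-connected maps. So all three are $\UV$.

If $i,j\notin S$, then $P'_S=P_S$, and $P'_{S\cup\{i\}}$ is the union of $P_{S\cup\{i\}}$ and $R\cap P_{S\cup\{j\}}$ along $P_{S\cup\{i,j\}}$. It is thus controlled Poincar\'e and $\UV$. The last claim holds since $\G/\PL$ is simply connected, so that reductions extend over cells of dimension at most $2$.
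\end{proof}

\begin{Lemma}\label{spread}
Every patch space is controlled equivalent to a patch space $P$ in which all inclusions $P_S\to P$ are controlled $2$-connected.
\end{Lemma}

\begin{proof}
Let $I=\{0,\dots,m\}$, and let $K$ be the $2$-skeleton of a fine triangulation of the given space. All applications of Lemma \ref{trade} in this proof use the minimal choice of $L$.

For $j=1,\dots,m$ in turn, straighten $P_j$ and apply that lemma with $i=0$. By cellular approximation, after the $j$th step the map $K\to P$ has a controlled deformation into $P_0\cup P_{j+1}\cup\dots\cup P_m$. In the end it thus deforms into $P_0$. Now straighten $P_0$, and apply the lemma with $j=0$ and $i=1,\dots,m$ in turn. After the $i$th step, $K\to P$ has a controlled deformation into $P_{\{0,\dots,i\}}$.

Consequently every small $2$-sphere in $P$ has a controlled deformation into $P_I$, and so into every stratum. As $P_S$ and $P$ are both $\UV$, this gives the claim.
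\end{proof}

\subsubsection*{Existence of patch structures}

The next result is a version of Jones' patch decomposition \cite{Jones}, with few enough patches for all strata to lie in the range of surgery. We obtain this bound from Schwarz's description of sectional category by fibrewise joins \cite{Schwarz}.

\begin{Prop}\label{exist}
If $X$ is as in the Main Theorem and $\pob(X)=0$, then $X$ is homotopy equivalent to a patch space in the uncontrolled sense.
\end{Prop}

\begin{proof}
Let $\nu$ be the Spivak fibration, normalised to rank $0$. The first obstruction to a PL reduction of $\nu$ lies in $H^3(X;\Z/2)$. It is also the first obstruction to a euclidean reduction, and it vanishes because $\ob(X)$ has odd order. As $\pi_3(\G/\PL)=0$, the map $X\to\B(\G/\PL)$ lifts to the $4$-connected cover. Pulling back the path fibration, we get a fibration $V\to X$, with $3$-connected fibre of finite type, such that $\nu$ has a PL reduction over $V$.

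Suppose first that $d=6$. By \cite{Klein}, an $r$-connected map from a finite $n$-complex to $X$ underlies a Poincar\'e embedding if $n\leq d-3$ and $r\geq 2n-d+2$. Applied to the $2$-skeleton this gives $X\simeq P_0\cup P_1$, where $P_0$ is equivalent to the $2$-skeleton and $P_{\{0,1\}}\to P_0$ is $3$-connected. So all three strata have fundamental group $\pi$. By duality $P_1$ has no cohomology above degree $3$. Hence both patches lift to $V$, and we are done.

From now on let $d\geq7$, and put
\[ m=\lfloor d/5\rfloor+1,\qquad k=\lfloor d/2\rfloor,\qquad q=d-k. \]
Then $m\geq2$, $d-m\geq5$ and $k\geq3$.

\smallskip
\emph{Step 1. There is a patch space $Y$, indexed by $\{1,\dots,m\}$, with a $k$-connected degree one map to $X$.}

For $\emptyset\neq S\subseteq\{1,\dots,m\}$ let $V_S$ be the fibre product over $X$ of copies of $V$ indexed by $S$. It has finite skeleta and fundamental group $\pi$. The homotopy colimit $J$ of the $V_S$ is the $m$-fold fibrewise join, so $J\to X$ is $(5m-1)$-connected. Since $5m-1\geq d$, the Spivak class $\rho\in\pi_d\Th(\nu)$ lifts to $\pi_d\Th(\nu|J)$.

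We construct dissected complexes $J=Y^0,Y^1,\dots,Y^m=Y$, with stratum-preserving maps $Y^j\to Y^{j-1}$ and compatible lifts of $\rho$, as follows. If $\min S>j$, then $Y^j_S\simeq V_S$. If $\min S\leq j$, then $Y^j_S$ is a finite Poincar\'e pair with fundamental class induced by $\rho$, and $Y^j_S\to V_S$ is $\lfloor(d+1-|S|)/2\rfloor$-connected.

Given $Y^{j-1}$, let $B=\bigcup_{i<j}Y^{j-1}_{\{i,j\}}$. This is a Poincar\'e ad with faces indexed by $t>j$. Make a representative of $\rho$ transverse to the dissection and, over the $j$th patch, to the zero section of the PL reduction. We obtain a manifold $M$ with faces $\partial_-M$ and $\partial_tM$, $t>j$, and a map of ads $M\to Y^{j-1}_j$ covered by a bundle map. It restricts to a normal map $\varphi\colon\partial_-M\to B$. Any bordism of these data is realised by a homotopy of $\rho$.

We can make $\varphi$ an equivalence on all strata. For $j=1$ there is nothing to do, for $1<j<m$ use Lemma \ref{pipi}, and for $j=m$ use the first assertion of Lemma \ref{ident}(ii). Next we do surgery below the middle dimension on the strata of $M$, relative to $\partial_-M$ and in order of increasing dimension, to achieve the required connectivity. Define $Y^j$ by replacing the strata with $\min S=j$ by the corresponding strata of $\cyl(\varphi)\cup M$. The Pontryagin--Thom collapse provides the lift of $\rho$.

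In the end, the stratum $S$ contributes to $(J,Y)$ only cells of dimension at least
\[ \lfloor(d+1-|S|)/2\rfloor+1+(|S|-1)\geq k+1. \]
So $Y\to J\to X$ is $k$-connected. It has degree one because $\rho$ lifts.

\smallskip
\emph{Step 2. We can write $X\simeq Y\cup_AA'$, where $A$ is a finite complex of dimension at most $q$, $A'$ is equivalent to a finite $2$-complex, and all four spaces have fundamental group $\pi$.}

The kernel of $Y\to X$ satisfies Poincar\'e duality. So $(X,Y)$ has no homology in degrees $\leq k$ and no cohomology in degrees $>q+1$, with any coefficients. By the usual argument \cite[Lemma 2.3]{Wall}, $X$ is obtained from $Y$ by attaching finitely many cells of dimensions $k+1$ and $q+1$. Here, for even $d$, we first make the stably free kernel free by connected sum with copies of $S^k\times S^k$ inside a patch.

Let $K\to Y$ be a map from a finite $2$-complex inducing an isomorphism on $\pi_1$. Let $A_0=K\vee\bigvee S^k\to Y$ be given by the attaching maps of the $(k+1)$-cells, and put $A_0'=K\vee\bigvee D^{k+1}$. For even $d$ take $A=A_0$ and $A'=A_0'$. For odd $d$, the map
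\[ \pi_{k+1}(A_0',A_0)\to\pi_{k+1}(Y\cup_{A_0}A_0',Y) \]
is an isomorphism of free $\Z\pi$-modules. So the attaching map of each $(k+2)$-cell can be taken to send one hemisphere to $A_0'$, the equator to $A_0$, and the other hemisphere to $Y$. Attach these last hemispheres to $A_0$ to obtain $A$. Let $A'$ be the union of $A$, $A_0'$ and the $(k+2)$-cells. It collapses to $A_0'\simeq K$.

\smallskip
\emph{Step 3. Absorbing $A$ into a new patch.}

Write $h\colon A\to Y$ for the map from Step 2. The dissection of $Y$ is pulled back from the dual cells of $\Delta^{m-1}$. By transversality we may therefore assume that $h$ preserves a dissection of $A$ with $\dim A_S\leq q+1-|S|$. Put $A_{\leq j}=A_1\cup\dots\cup A_j$, and add an empty patch $Y_0$. For $j=1,\dots,m$ we change the dissection of $Y$ to a Poincar\'e dissection indexed by $\{0,\dots,m\}$ such that
\begin{itemize}
\item the patches $Y_1,\dots,Y_m$ have PL reductions, and $h(A_t)\subseteq Y_t$ for $t>j$;
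\item $h(A_{\leq j})\subseteq Y_0$, and up to homotopy $Y_0$ is obtained from $A_{\leq j}$ by attaching cells of dimension at most $2$.
\end{itemize}
To pass from $j-1$ to $j$, straighten $Y_j$ to a manifold $M$. Keeping $h$ fixed on $A_{\leq j-1}$, put $h|A_j$ in general position, one stratum at a time. The image of $A_j\setminus A_{\leq j-1}$ then misses $Y_0$ and has codimension at least $d-q\geq3$ in each stratum. On $A_j\setminus A_{\leq j-1}$ the map $h$ is injective away from a set of dimension at most $2q-d\leq1$. Up to homotopy, making identifications along a $1$-dimensional polyhedron amounts to attaching cells of dimension at most $2$. So Lemma \ref{trade}, with $i=0$ and $L=Y_{\{0,j\}}\cup h(A_j)\cup M^{(2)}$, completes the step.

Finally replace $Y_0$ by $Y_0\cup_AA'$. The union of the patches becomes $X$. The new patch is equivalent to a $2$-complex with fundamental group $\pi$, so it has a PL reduction. It is a Poincar\'e pair by the five lemma, since $X$ and the union of the other patches satisfy duality and $Y\to X$ has degree one.
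\end{proof}

\subsubsection*{Improving the control}

\begin{Prop}\label{improve}
Let $p\colon Z'\to Z$ be a space over $Z$ which is a polyhedron of dimension $d$ and is controlled equivalent to a patch space of dimension $d$. Give $Z'$ a metric, and assume one of the following.
\begin{enumerate}
\item[(A)] We are in the uncontrolled case, and $\ptso(Z')=0$.
\item[(B)] $Z$ is a polyhedron of dimension $d$, and $p$ is a homotopy equivalence.
\end{enumerate}
Then for every $\eta>0$ there is a polyhedron $Z''$ of dimension $d$ which is a patch space over $Z'$ with all estimates less than $\eta$, and whose control map $Z''\to Z'$ is a controlled equivalence over $Z$. The estimate over $Z$ does not depend on $Z'$ or $\eta$.
\end{Prop}

\begin{proof}
We call control over $Z$ \emph{coarse} and control over $Z'$ \emph{fine}. The construction starts without any fine hypothesis, so the fine estimates can be prescribed as in (\ref{conv}). We take them so small that fine control implies coarse control.

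By Lemma \ref{spread} there are a patch space $P$ over $Z$, indexed by $\{0,\dots,m\}$, and a coarse equivalence $e\colon P\to Z'$ which is coarsely $2$-connected on each stratum. Put $P_{\leq j}=P_0\cup\dots\cup P_j$. We construct polyhedra $Y^j$ of dimension $d$, with strata $Y^j_S$ for $\min S\leq j$, together with
\begin{itemize}
\item a stratum-preserving map $g\colon Y^j\to P_{\leq j}$ which is a coarse equivalence on each stratum;
\item a map $c\colon Y^j\to Z'$, coarsely homotopic to $eg$, for which all these strata are finely Poincar\'e and finely $\UV$.
\end{itemize}
The patches will be equivalent to PL manifolds, so that $Z''=Y^m$ with control map $c$ proves the proposition.

Suppose that $Y^{j-1}$ is given, where $Y^{-1}=\emptyset$. Let $B=\bigcup_{i<j}Y^{j-1}_{\{i,j\}}$. If $j>0$, it is a finely Poincar\'e ad with faces indexed by $t>j$, and its strata are finely $\UV$. Let $Q$ be the mapping cylinder of $g\colon B\to P_j$. Extend $c$ over $Q$ using $e$ and the coarse homotopy. Then $Q$ is a coarsely Poincar\'e ad with faces $\partial_-Q=B$ and $\partial_tQ$, $t>j$. The reduction over $P_j$ gives a normal map of ads $f\colon M\to Q$. We claim that after a normal bordism
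\begin{equation}\tag{$*$}
\begin{gathered}
\varphi=f|\partial_-M\text{ is a fine equivalence on all strata, and}\\
f\text{ is a coarse equivalence on all strata.}
\end{gathered}
\end{equation}

For $j<m$ we apply Lemma \ref{pipi} twice: first to $\varphi$ with fine control, and then to $f$, relative to $\partial_-M$, with coarse control.

For $j=m$ the complex $B$ is closed, and $\varphi$ has an obstruction $\sigma_{Z'}(\varphi)\in\L_{d-1}(Z')$. In case (A) it is $\pm\pob(Z')=0$, by Lemma \ref{ident}(ii) applied to
\[ F\colon Y^{m-1}\cup\cyl(\varphi)\cup M\longrightarrow Y^{m-1}\cup Q\simeq Z'. \]
In case (B) its image under the isomorphism $p_*$ is $\sigma_Z(\varphi)$, which vanishes because $\varphi$ bounds $f$. In both cases we can make $\varphi$ a fine equivalence, and we attach the bordism used to $M$.

Now $f$ has a coarse obstruction $\sigma_Z(f)\in\L_d(Z)$, and this lies in the image of $\L_d(Z')$. In case (B) this is clear. In case (A) it follows from Lemma \ref{ident}(i), because the source of $F$ is now finely Poincar\'e, $\sigma(F)=\sigma_Z(f)$ and $\ptso(Z')=0$. By (\ref{surg})(c) over $Z'$, we can cancel $\sigma_Z(f)$ by attaching a bordism to $\partial M$ in such a way that $\varphi$ remains a fine equivalence. Coarse surgery relative to the boundary then gives $(*)$.

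By $(*)$ and the choice of $P$, the map $cf$ is coarsely $2$-connected on each stratum $M_U$, $U\subseteq\{j+1,\dots,m\}$. Apply (\ref{BW}) to these strata in order of increasing dimension, extending the homotopies over collars. This changes $cf$ by a coarse homotopy, relative to $\partial_-M$, to a map for which all $M_U$ are finely $\UV$. Take $\varphi$ to be piecewise linear and put
\[ Y^j=Y^{j-1}\cup_B\cyl(\varphi)\cup M. \]
Extend $c$ by the new map on $M$ and by projection to $B$ on the cylinder, and extend $g$ using $f$. The new strata are those of $\cyl(\varphi)\cup M$. As $\varphi$ is a fine equivalence on all strata, they are finely equivalent, as pairs, to the manifolds $M_U$. So they are finely Poincar\'e and finely $\UV$, and the induction is complete.
\end{proof}

\subsubsection*{Passage to the limit}

The remaining argument is that of \cite{BFMW}, except that we use an inverse limit in place of nested neighbourhoods in euclidean space.

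\begin{proof}[Proof of the Main Theorem]
Suppose that $\ptso(X)=0$, and let $Z_0\simeq X$ be a polyhedron of dimension $d$. By Proposition \ref{exist}, case (A) of Proposition \ref{improve} applies to $Z_0$. Using it once, and case (B) repeatedly, we find homotopy equivalences of $d$-dimensional polyhedra
\[ Z_0\xleftarrow{p_0}Z_1\xleftarrow{p_1}Z_2\xleftarrow{p_2}\cdots \]
such that $Z_{i+1}$ is $2^{-i}$-Poincar\'e over $Z_i$, and $p_{i+1}$ is a $2^{-i}$-equivalence over $Z_i$. The choices are made in the following order. Once $Z_i$ is constructed, give it a metric $\rho_i$ for which $p_{i-1}$ does not increase distances. Then choose $\delta_i\leq2^{-i}$ so small that case (B) over $Z_i$ turns $\delta_i$-hypotheses into a $2^{-i}$-conclusion. Then construct $Z_{i+1}$ with $\eta=\delta_i$.

Let $Y=\varprojlim Z_i$, with projections $q_i$ and metric $\sum_i2^{-i}\min(1,\rho_i)$. It is compact and of dimension at most $d$. Below, $O(2^{-i})$ denotes a bound whose constant depends only on $d$. A subset of $Y$ has diameter $O(2^{-i})$ if its image in $Z_{i-1}$ does.

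For $i\geq1$ choose a homotopy inverse $g_i$ of $p_i$, with homotopies of size $2^{-i+1}$ over $Z_{i-1}$. For fixed $i$ and $l$, the composites
\[ Z_i\xrightarrow{g_{n-1}\cdots g_i}Z_n\longrightarrow Z_l \]
converge uniformly as $n\to\infty$, since for large $n$ consecutive ones are $2^{-n+1}$-homotopic. The limits define maps $s_i\colon Z_i\to Y$. They satisfy $s_i=s_{i+1}g_i$, and $q_{i-1}s_i$ is $O(2^{-i})$-close to $p_{i-1}$. Concatenating the homotopies for $l=i$ gives $q_is_i\simeq\id$, with tracks of size $O(2^{-i})$ over $Z_{i-1}$. In the other direction we have homotopies
\[ s_iq_i=s_{i+1}g_ip_iq_{i+1}\simeq s_{i+1}q_{i+1} \]
with tracks of diameter $O(2^{-i})$ in $Y$, and $s_iq_i$ converges uniformly to $\id_Y$. Concatenation gives $s_iq_i\simeq\id_Y$, with tracks of diameter $O(2^{-i})$.

Thus $Y$ is $\epsilon$-dominated by finite polyhedra for every $\epsilon>0$, and so is an ANR by Hanner's theorem \cite{Hanner}. Moreover $Y\simeq X$, and $q_{i+1}$ is an $O(2^{-i})$-equivalence over $Z_i$.

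It remains to compute the local homology at $y\in Y$. For a compact neighbourhood $N$ of $y$, and for $N=\{y\}$, consider
\[ D_N=-\cap[Y]\colon\check H^{d-n}(N)\longrightarrow H_n(Y,Y\setminus N). \]
The controlled inverse of the duality map of $Z_{i+1}$ over $Z_i$, transported along $q_{i+1}$, inverts the duality map of $Y$ up to a shift of supports by $O(2^{-i})$ in $Z_i$. Hence there is a constant $C$ with the following property. If $N_i$ is the preimage of the closed ball of radius $C2^{-i}$ about $q_i(y)$, then the kernel and cokernel of $D_{N_i}$ map trivially to those of $D_{\{y\}}$. The $N_i$ form a neighbourhood basis of $y$, and $D_{\{y\}}$ is the colimit of the $D_N$ over all compact neighbourhoods. So $D_{\{y\}}$ is an isomorphism, and $Y$ is a homology $d$-manifold.

Conversely, let $X$ be homotopy equivalent to a closed homology manifold $Y$. Such a $Y$ satisfies Poincar\'e duality with arbitrarily fine control over itself \cite{Quinn}. A mapping cylinder neighbourhood of $Y$ in a euclidean space is therefore a polyhedron $Q$, with a homotopy equivalence $F\colon Q\to X$, which is $\delta$-Poincar\'e over $X$ for every $\delta$. Since $\sigma(F)=0$, Lemma \ref{ident}(i) gives $\ptso(X)=0$.
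\end{proof}

\section{Consequences and addenda}

\subsubsection*{Relation to the literature}
\begin{enumerate}
\item The Main Theorem restores the existence statement of \cite[Main theorem]{BFMW} for oriented complexes. Together with \cite[Main Theorem]{HLWW}, or with Proposition \ref{seven} below, it disproves \cite[Theorem 16.6]{FP}. Neither of the two conflicting statements is used in our proof.
\item For the complexes $E$, the two patches of \cite[Proposition 3.4]{HLWW} can take the place of Proposition \ref{exist}.
\item We do not prove the other half of \cite[Main theorem]{BFMW}, the classification of the realisations of $X$ up to $s$-cobordism. Nor do we treat non-orientable complexes or the disjoint disks property.
\end{enumerate}

\subsubsection*{The lowest dimension}

The following example is detected by the operation $P^1\beta$, which Thom used to find homology classes that are not represented by manifolds \cite{Thom}.

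\begin{Prop}\label{seven}
There is a simply connected Poincar\'e complex $X$ of dimension $7$ with $\ptso(X)=0$ which receives no degree one map from a closed oriented topological manifold. In particular, its Spivak fibration has no euclidean reduction.
\end{Prop}

\begin{proof}
Let $K=S^2\cup_3e^3$. We first show that $\alpha_1\in\pi_6(S^3)$ lifts along the pinch map $K\to S^3$. Let $F$ be the fibre of this map, as studied in \cite{CMN}. By the Serre spectral sequence, $F$ has the homology groups of $\Omega S^3$, and $\partial\colon\Omega S^3\to F$ has degree $3$ in each positive even dimension. So generators $x_i\in H^{2i}(F)$ pull back to $3y_i$, where the $y_i$ are the divided powers generating $H^*(\Omega S^3)$. It follows that $x_1^2=6x_2$ and $x_1x_2=9x_3$.

Localise at $3$. By the Gysin sequence, the $2$-connected cover $\widetilde F$ has $H_3=\Z/3$, $H_4=0$ and $H_5=\Z/9$, and $H^6(\widetilde F)$ is generated by $x_3$. For the $2$-connected cover of $\Omega S^3$, the group $H^6=\Z/3$ is generated by $y_3$. So $\partial$ induces the zero map on $H^6$ of these covers, and hence on $H_5$. Since $K(\Z/3,3)$ has no homology in degrees $4$, $5$ and $6$, the Hurewicz map $\pi_5\widetilde F\to H_5\widetilde F$ is an isomorphism. Thus $\partial\alpha_1=0$, and $\alpha_1$ lifts to some $\gamma\in\pi_6(K)$. In $K_\gamma=K\cup_\gamma e^7$ we have $P^1\beta x\neq0$ for a generator $x\in H^2(K_\gamma;\Z/3)$.

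Let $M$ be the boundary of a regular neighbourhood of $K$ in $\R^8$. It is simply connected, and its reduced homology below the top degree is $\Z/3$ in degrees $2$ and $4$. Write $M=M^\circ\cup_\omega e^7$. The projection to $K$ is $4$-connected, so it has a homotopy section $s\colon K\to M^\circ$. Put
\[ X=M^\circ\cup_{\omega+s\gamma}e^7. \]
The spaces $X$, $M$ and $K_\gamma$ all map to $M^\circ\cup_\omega e^7\cup_{s\gamma}e^7$, and there $[X]=[M]+[K_\gamma]$. Products of positive degree classes vanish in $K_\gamma$. So $X$ has the same cup product pairings as $M$ over every field, and is a Poincar\'e complex.

Let $N$ be a closed oriented topological $7$-manifold. Its Wu class $v\in H^4(N;\Z/3)$ satisfies $\beta v=0$, since $\mathrm{BSO}\to\mathrm{BSTop}$ is a $3$-local equivalence in this range. Hence $P^1\beta z=v\,\beta z=\beta(vz)=0$ for all $z\in H^2(N;\Z/3)$. Applied to $M$, this shows that $\langle P^1\beta x,[X]\rangle=\langle P^1\beta x,[K_\gamma]\rangle\neq0$. Applied to a general $N$, it then excludes a degree one map $N\to X$.

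Finally, as $X$ is simply connected, $\pS_7(X)$ is the reduced group $\widetilde H_6(X;\bL)$. By the Atiyah--Hirzebruch spectral sequence this is a quotient of $H_2(X;\Z)=\Z/3$. Since $\pob(X)$ is $2$-primary torsion, $\ptso(X)=0$.
\end{proof}

\begin{proof}[Proof of the Corollary]
The complexes $E$ have $\ptso(E)=0$, so the Main Theorem applies to them. It also applies to the complex of Proposition \ref{seven}, and gives a homology $7$-manifold without a reduction. Its products with spheres are examples in all higher dimensions.

Now let $Y$ be a closed oriented homology manifold of dimension at most $6$. Multiplying by a sphere, we may assume that the dimension is $6$. Then $\pob(Y)=0$ by the Main Theorem, and \cite[Corollary 3.2]{HLWW} provides a reduction.
\end{proof}

\subsubsection*{Simply connected and aspherical complexes}

\begin{Cor}
Let $X$ be an oriented finite Poincar\'e complex of dimension $d\geq6$.
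\begin{enumerate}
\item If $X$ is simply connected, it is homotopy equivalent to a closed homology manifold if and only if the reduction obstruction $\ob(X)$ has odd order.
\item If $X$ is aspherical and $\pi_1X$ satisfies the K- and L-theoretic Farrell--Jones conjectures, then $X$ is homotopy equivalent to a closed homology manifold.
\end{enumerate}
\end{Cor}

\begin{proof}
In case (i) the assembly map is surjective, so $\ptso(X)=0$ is equivalent to $\pob(X)=0$, and we conclude by (\ref{tso}). In case (ii) the assembly map is an isomorphism, so $\pS_d(X)=0$.
\end{proof}

Statement (ii) goes back to Bartels, L\"uck and Weinberger \cite{BLW}. Since the erratum it has required the additional hypothesis that $X$ has a euclidean reduction, see \cite[Remark 7.31]{Lueck}.

\end{document}
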